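\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RD}{{\mathbb{R}^2}}
\newcommand{\St}{\mathbf{S}}
\DeclareMathOperator{\divv}{div}

\begin{document}

\title[Stationary Euler flows with sublinear energy growth]{Sharp rigidity for stationary 2D Euler flows with sublinear energy growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a classical solution of the stationary Euler equations in $\RD$ is a circular flow if its energy in the disk of radius $R$ is $o(R)$ along a sequence $R\to+\infty$ and its stagnation set has at most one bounded component. The statement is false with $O(R)$ in place of $o(R)$, and it is false with two bounded components. In particular, every finite energy flow with connected stagnation set is circular. This was conjectured by De Regibus, Esposito and Ruiz, who proved it under an additional condition on the vorticity at infinity. The proof combines a maximum principle for the pressure with a momentum inequality for the minimum of the stream function over symmetric segments.
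\end{abstract}

\maketitle

\section{Introduction}

We study classical solutions, meaning $v$ and $p$ of class $\mathcal C^1$, of the stationary Euler equations
\begin{equation}\label{Eu}\tag{E}
\begin{cases}
v\cdot\nabla v=-\nabla p&\text{in }\RD,\\
\divv v=0&\text{in }\RD,
\end{cases}
\end{equation}
for a velocity field $v=(v_1,v_2)$ and a pressure $p$. With the convention $(x_1,x_2)^\perp=(-x_2,x_1)$, we write $v=(\nabla u)^\perp$ for a stream function $u\in\mathcal C^2(\RD)$. In terms of the vorticity $\omega=\Delta u$ and the Bernoulli function $B=p+\frac12|v|^2$, the first equation reads
\begin{equation}\label{Eu2}\tag{E2}
\nabla B=\omega\,\nabla u.
\end{equation}
Thus both $u$ and $B$ are constant along streamlines. The flow is called \emph{circular} if $u$ is radially symmetric about some point.

The rigidity problem asks which conditions force a solution to be a shear flow or a circular flow. Hamel and Nadirashvili~\cite{HN19} proved that flows in the plane with speed bounded between two positive constants are shear flows, and Gui, Xie and Xu~\cite{GXX24} characterized bounded shear flows through their sets of directions. Circular symmetry is known, under various hypotheses, in disks, annuli and exterior domains~\cite{CFZ24,HN23,WZ23}, for compactly supported velocities~\cite{Ru23}, and for vorticities of one sign~\cite{FWXZ26,GPSY21}. In the opposite direction, there are noncircular flows with finite energy~\cite{MPW12}, and even with compact support~\cite{EFR24}. Many rigidity theorems exclude such examples by a condition on the stagnation set
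\[
\St=\{x\in\RD: v(x)=0\}.
\]

Our starting point is the work of De Regibus, Esposito and Ruiz~\cite{DER}. They showed that if $v\in L^2(\RD)$ and $\St$ is connected, then
\begin{equation}\label{semilinear}
-\Delta u=f(u)\quad\text{in }\RD
\end{equation}
for a continuous function $f$. They conjectured that such flows are circular, and proved it \cite[Theorem 1.2]{DER} when, in addition,
\begin{equation}\label{H}\tag{H}
\omega\text{ has no local extrema outside some disk.}
\end{equation}

Here we prove the conjecture, and we also find how far its two hypotheses can be relaxed. Finite energy is replaced by
\begin{equation}\label{G}\tag{G}
\liminf_{R\to+\infty}\frac{\mathcal E(R)}{R}=0,\qquad\text{where }\ \mathcal E(R)=\int_{\{|x|<R\}}|\nabla u|^2\,dx.
\end{equation}
This holds if $v\in L^q(\RD)$ for some $q\in[2,4]$, by H\"older's inequality, or if $|v(x)|=o(|x|^{-1/2})$ at infinity. In particular it admits vortices with nonzero circulation and $|v|\sim1/|x|$, whose energy is infinite.

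The first theorem describes the structure of flows satisfying~\eqref{G}. By a \emph{closed streamline} we mean a nonconstant periodic orbit of $v$.

\begin{theorem}\label{thm0}
Let $v\in\mathcal C^1(\RD)$, $v\not\equiv0$, be a solution of~\eqref{Eu} satisfying~\eqref{G}. Then:
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $v$ has a closed streamline, and $\St$ has a bounded connected component.
\item\label{A2} Suppose that $\St$ has only one bounded component $\St_0$. After replacing $u$ by $\pm u$ plus a constant, and with $L=\inf u\in[-\infty,1)$ and $I=u(\RD)$, the following hold:
\begin{enumerate}
\item[i)] $\max u=1$, $\St_0=\{u=1\}$, and $\St\setminus\St_0=\{u=L\}$ (possibly empty); for each $c\in(L,1)$ the set $\{u=c\}$ is a closed streamline whose interior is $\{u>c\}$;
\item[ii)] $B=-F(u)$ for some $F\in\mathcal C^1(I)$, and~\eqref{semilinear} holds with $f=F'$;
\item[iii)] for all $x\in\RD$,
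\begin{equation}\label{P}\tag{P}
F(c)\le F(u(x))+\tfrac12|\nabla u(x)|^2\quad\text{whenever }c\in I,\ c\le u(x).
\end{equation}
\end{enumerate}
\end{enumerate}
\end{theorem}

This extends \cite[Theorem 1.1]{DER}. The new item is~\eqref{P}, which is automatic here and takes over the role of assumption~\eqref{H}. It leads to our main result.

\begin{theorem}\label{thm}
Let $v\in\mathcal C^1(\RD)$ be a solution of~\eqref{Eu} satisfying~\eqref{G}, and assume that $\St$ has at most one bounded connected component. Then $v$ is a circular flow. More precisely, either $v\equiv0$, or $u$ is radially symmetric about a point $q$ and
\[
\RD\setminus\St=\{x:r_1<|x-q|<r_2\}\quad\text{for some }0\le r_1<r_2\le+\infty.
\]
If moreover $v\in L^2(\RD)$, the pressure can be normalized so that $p\to0$ at infinity. Then $p,B\in L^1(\RD)$ and $\int_\RD B\,dx=0$.
\end{theorem}

Both hypotheses are sharp. The shear flow $v=(e^{-x_2^2},0)$ has $\St=\emptyset$ and $\mathcal E(R)\le CR$. There is also a noncircular flow with $\mathcal E(R)\le CR$ and exactly one stagnation point (Remark~\ref{rem:saddle}). Since multiples of solutions are solutions, the zero in~\eqref{G} cannot be replaced by any positive upper bound. On the other hand, two circular vortices with disjoint compact supports form a smooth noncircular flow of finite energy, whose stagnation set can have just two bounded components (Remark~\ref{rem:two}). Under~\eqref{H} it is also shown in~\cite{DER} that $\omega\in L^1(\RD)$ and that $v$, $\omega$, $B$ vanish at infinity. These properties fail without~\eqref{H}, see Remark~\ref{rem:decay}.

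Apart from~\cite{DER}, the closest result is that of Ruiz~\cite{Ru23}, where $\RD\setminus\St$ is a bounded annular domain. For flows of class $\mathcal C^1(\RD)$ this is the case $r_2<+\infty$ of Theorem~\ref{thm}. The results of~\cite{FWXZ26,GPSY21} need no information on $\St$, but they require an integrable vorticity of one sign, whereas we assume nothing on $\omega$. The exterior problems in~\cite{CFZ24,HN23} concern flows whose speed stays away from zero at infinity and whose streamlines are asymptotically circular.

We briefly describe the proofs. In~\cite{DER} the streamlines are shown to be closed because $u$ has small oscillation on suitable large circles. That argument is not available under~\eqref{G}. We use instead a weak $L^1$ bound for $B$, which shows that a family of unbounded streamlines carrying vorticity costs energy of order at least $R$. Irrotational regions have the same cost. Once the streamlines are known to be closed, we derive~\eqref{semilinear} from the Bernoulli function as in~\cite{DER}. Inequality~\eqref{P} comes from the equation $\divv(|v|^{-2}\nabla p)=0$, which is conjugate to the equation for the flow angle used in~\cite{GXX24,HN19}. The maximum principle for the pressure away from $\St$ has also been exploited by Gui, Li, Xie and Xu~\cite{GLXX26}.

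For the symmetry we consider, in the half-plane $\{x_1>0\}$, the function
\[
m(x_1,x_2)=\min_{|s|\le x_1}u(s,x_2).
\]
The flux of horizontal momentum is divergence free when computed from $u$. We show that its divergence is a nonnegative measure when it is computed from $m$. By~\eqref{P}, the mass of this measure within distance $R$ of the origin is at most $5\mathcal E(2R)/R$, so it vanishes. This yields the reflection property by which Brock~\cite{Bro00} defines local symmetry. The construction was suggested by Brock's continuous Steiner symmetrization~\cite{Bro95,Bro00}, the tool used in~\cite{DER,Ru23,WZ23}. However, we use no result on rearrangements, and we need no integrability of $f(u)$ or $F(u)$.

Section~\ref{sec:structure} contains the proof of Theorem~\ref{thm0}. The function $m$ is studied in Section~\ref{sec:min} and applied to semilinear equations in Section~\ref{sec:radial}. Section~\ref{sec:main} gives the proof of Theorem~\ref{thm} and the examples.

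\subsection*{Notation} The open disk of center $q$ and radius $R$ is $D_q(R)$, and $D(R)=D_0(R)$. The Lebesgue measure of a set $A$ is $|A|$, and $\partial_i=\partial_{x_i}$. The interior of a Jordan curve is the bounded component of its complement; on such a curve, $\nu$ is the outer unit normal and $\tau=\nu^\perp$.

\section{Proof of Theorem~\ref{thm0}}\label{sec:structure}

Since $u\in\mathcal C^2(\RD)$, Sard's theorem shows that almost every $c\in\R$ is a regular value of $u$. For such $c$, each component of $\{u=c\}$ is either a closed streamline or an unbounded streamline. We begin with two results that need no assumption on $\St$.

\begin{lemma}\label{lem:weak}
There is a universal constant $C$ such that, for every solution of~\eqref{Eu} and every $R>0$, there exists $k_R\in\R$ with
\[
|\{x\in D(R):|B(x)-k_R|\ge t\}|\le \frac{C}{t}\,\mathcal E(2R)\quad\text{for all }t>0.
\]
\end{lemma}

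\begin{proof}
By scaling we may take $R=1$. Let $N=\frac1{2\pi}\log|x|$, fix $\zeta\in\mathcal C_c^\infty(D(1))$ equal to $1$ near the origin, and set $K=\zeta\nabla N$. Then $\divv K=\delta_0-\rho$ with $\rho\in\mathcal C_c^\infty(D(1))$. Put $g_{ij}=v_iv_j\mathbf 1_{D(2)}$. Since $\partial_ip=-\sum_j\partial_j(v_iv_j)$, in $D(1)$ we have
\[
p-\rho*p=-\sum_{i,j}\partial_jK_i*g_{ij},\qquad \partial_i(\rho*p)=-\sum_j\partial_j\rho*g_{ij}.
\]
The distribution $\partial_jK_i-\partial_{ij}N=\partial_j((\zeta-1)\partial_iN)$ is a bounded function. Hence, with $k_1=(\rho*p)(0)$,
\[
|B-k_1|\le\sum_{i,j}|\partial_{ij}N*g_{ij}|+\tfrac12|v|^2+C\mathcal E(2)\quad\text{a.e. in }D(1).
\]
The Calder\'on--Zygmund theorem \cite[Chapter II]{St70} gives
\[
|\{|\partial_{ij}N*g_{ij}|\ge t\}|\le \frac Ct\|g_{ij}\|_{L^1}\le\frac Ct\,\mathcal E(2).
\]
The other two terms are handled by Chebyshev's inequality in $D(1)$.
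\end{proof}

\begin{proposition}\label{prop:irrot}
Let $v$ solve~\eqref{Eu} and satisfy~\eqref{G}. If an open set $U$ meets no closed streamline, then $\omega\equiv0$ in $U$.
\end{proposition}

\begin{proof}
Suppose that the open set $U\cap\{\omega\ne0\}$ is not empty. The gradient of $u$ cannot vanish identically there, so this set contains a segment along which the derivative of $u$ does not vanish. By~\eqref{Eu2}, both $u$ and $B$ are strictly monotone on that segment. We can therefore find two compact subsegments $\Sigma_1,\Sigma_2$, contained in some disk $D(R_0)$, and numbers $\e,\delta>0$ such that
\[
\operatorname{dist}\big(B(\Sigma_1),B(\Sigma_2)\big)\ge2\e,\qquad |u(\Sigma_1)|\ge\delta,\qquad |u(\Sigma_2)|\ge\delta.
\]

Let $R>R_0$ and $A=\{x\in D(R):|B(x)-k_R|\ge\e\}$. At least one of the two subsegments, say $\Sigma_i$, is contained in $A$. If $c\in u(\Sigma_i)$ is a regular value, the component of $\{u=c\}$ that meets $\Sigma_i$ is not a closed streamline, so it is unbounded. As $B$ is constant on it, the set $A\cap\{u=c\}$ has length at least $R-R_0$. By the coarea formula and Lemma~\ref{lem:weak},
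\[
\delta(R-R_0)\le\int_A|\nabla u|\,dx\le|A|^{1/2}\mathcal E(R)^{1/2}\le (C/\e)^{1/2}\,\mathcal E(2R).
\]
Since this holds for all $R>R_0$, it contradicts~\eqref{G}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm0}]
If there were no closed streamline, $u$ would be harmonic in $\RD$ by Proposition~\ref{prop:irrot}. Then $|v|^2$ would be subharmonic, so that $\pi(R-|x|)^2|v(x)|^2\le\mathcal E(R)$ for $R>|x|$, and~\eqref{G} would give $v\equiv0$. Hence closed streamlines exist.

Let $\Gamma$ be one of them and let $W$ be its interior. Being constant on $\Gamma$, the function $u$ has a critical point in $W$. Since $\Gamma\cap\St=\emptyset$, every component of $\St$ that meets $W$ is contained in $W$, and so is bounded. This proves~\ref{A1}.

Under the hypothesis of~\ref{A2}, the same argument shows that $\St\cap W=\St_0$ for every closed streamline. The set $u(\St_0)$ is an interval of measure zero, so we may assume that $u\equiv1$ on $\St_0$. We proceed in four steps.

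\medskip
\noindent{\bf Step 1. The closed streamlines form a nested family around $\St_0$.}
\medskip

Let $\Gamma$ and $W$ be as above and $c=u|_\Gamma$. The function $u$ is not constant in $\overline W$, and an extremum of $u|_{\overline W}$ can be attained in $W$ only at points of $\St_0$. It follows that $c\ne1$ and that, if $c<1$,
\begin{equation}\label{inside}
c<u<1\quad\text{in }W\setminus\St_0.
\end{equation}
If $c>1$ the reverse inequalities hold. Two distinct closed streamlines are disjoint and both surround $\St_0$, so one lies in the interior of the other. Thus the same alternative occurs for all of them. Replacing $u$ by $2-u$ if necessary, we assume that it is~\eqref{inside}. In particular, of two closed streamlines the inner one has the strictly larger level.

Let $J\subseteq(-\infty,1)$ be the set of levels of closed streamlines, and let $c\in J$. If $c<c'<1$, then $\{u=c'\}\cap W$ is nonempty, compact and free of critical points. It therefore consists of closed streamlines, and $c'\in J$. Next, take a compact neighborhood $Q$ of $\Gamma$ with $Q\cap\St=\emptyset$ and $u\ne c$ on $\partial Q$. For $c'$ close to $c$, the set $\{u=c'\}\cap Q$ is nonempty and disjoint from $\partial Q$, so again $c'\in J$. We conclude that $J=(L,1)$ for some $L\in[-\infty,1)$; Step 2 will show that $L=\inf u$.

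For $c\in(L,1)$, let $\Gamma_c$ be the unique closed streamline of level $c$ and $\Omega_c$ its interior. Set $\Omega=\bigcup_c\Omega_c$. We have shown that
\[
\Omega=\St_0\cup\bigcup_{L<c<1}\Gamma_c,\qquad \Omega_c=\Omega\cap\{u>c\}.
\]
If $z\in\partial\Omega$ and $c\in(L,1)$, then $z\notin\overline{\Omega_c}$, so $L<u\le c$ at the points of $\Omega$ near $z$. Hence $u=L$ on $\partial\Omega$. In particular $L$ is finite if $\Omega\ne\RD$.

\medskip
\noindent{\bf Step 2. We have $u\equiv L$ outside $\Omega$, and i) holds.}
\medskip

We may assume that $U=\RD\setminus\overline\Omega$ is not empty. By Proposition~\ref{prop:irrot}, $u$ is harmonic in $U$. Since $u=L$ on $\partial U$, the function $w=(u-L)\mathbf 1_U$ is locally Lipschitz, with $\nabla w=\mathbf 1_U\nabla u$ a.e.

Fix $r_0$ with $\St_0\subset D(r_0)$. We claim that $w$ has a zero on $\partial D(r)$ for every $r\ge r_0$. Otherwise $w$ has constant sign on this circle, say $w>\e>0$. As $w=0$ on $\St_0$, every $t\in(0,\e)$ is a value of $w$ in $D(r)$. Choose $t$ so that $L+t$ is a regular value of $u$. Then $\{w=t\}\cap D(r)$ is a compact subset of $U$ consisting of closed streamlines. This is impossible, and the claim follows.

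We now use a classical differential inequality of Carleman type. Let $\Phi(r)=\int_{D(r)}|\nabla w|^2\,dx$ and $\gamma_r=U\cap\partial D(r)$. By the claim and Wirtinger's inequality on an interval of length $2\pi r$,
\[
\|w\|_{L^2(\gamma_r)}\le2r\|\partial_\tau u\|_{L^2(\gamma_r)}\quad\text{for }r\ge r_0.
\]
The field $w\nabla u$ is locally Lipschitz and its divergence is $|\nabla w|^2$ a.e. Hence, for a.e.\ $r\ge r_0$,
\[
\Phi(r)=\int_{\gamma_r}w\,\partial_\nu u\,d\sigma\le2r\|\partial_\tau u\|_{L^2(\gamma_r)}\|\partial_\nu u\|_{L^2(\gamma_r)}\le r\,\Phi'(r).
\]
Thus $\Phi(r)/r$ is nondecreasing for $r\ge r_0$. Since $\Phi\le\mathcal E$, condition~\eqref{G} forces $\Phi\equiv0$, and so $w\equiv0$.

It follows that $L=\inf u$. The points outside $\Omega$ are minimum points of $u$, so they belong to $\St$. Together with Step 1, this proves i).

\medskip
\noindent{\bf Step 3. Proof of ii).}
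\medskip

Following \cite[Section 2]{DER}, for $c\in(L,1)$ we let $F(c)$ be the constant value of $-B$ on $\Gamma_c$. On a short segment transversal to $\Gamma_c$, the function $u$ is a $\mathcal C^1$ diffeomorphism onto a neighborhood of $c$. Therefore $F\in\mathcal C^1((L,1))$. With $f=F'$, equation~\eqref{Eu2} gives
\begin{equation}\label{BF}
B=-F(u),\qquad\omega=-f(u)
\end{equation}
in the set $\{L<u<1\}$.

Let $\ell\in\{L,1\}\cap I$ and $Z=\{u=\ell\}$, and note that $\partial Z\ne\emptyset$. If $z\in\partial Z$ and $r>0$, then $u(D_z(r))$ is a nondegenerate interval containing $\ell$. It therefore contains every $c\in(L,1)$ close enough to $\ell$. By continuity of $B$ and $\omega$, we get $F(c)\to-B(z)$ and $f(c)\to-\omega(z)$ as $c\to\ell$. So $F$ has a $\mathcal C^1$ extension to $\ell$, and~\eqref{BF} holds on $\partial Z$. On each component of the interior of $Z$, the functions $B$ and $\omega$ are constant. The boundary of such a component is a nonempty subset of $\partial Z$, so~\eqref{BF} holds there as well.

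\medskip
\noindent{\bf Step 4. Proof of iii).}
\medskip

Near any point of $\RD\setminus\St$ we can write $v=|v|(\cos\vartheta,\sin\vartheta)$ with $\vartheta$ of class $\mathcal C^1$. Using $\divv v=0$ and then~\eqref{Eu}, we find
\[
|v|^2\nabla\vartheta=v_1\nabla v_2-v_2\nabla v_1=(v\cdot\nabla v_2,\,-v\cdot\nabla v_1)=(\nabla p)^\perp.
\]
So the continuous field $X=|v|^{-2}\nabla p$ is locally equal to $-(\nabla\vartheta)^\perp$, and $\divv X=0$ in $\RD\setminus\St$ in the sense of distributions. Moreover, $v$ is a nonvanishing tangent field on the Jordan curve $\Gamma_c$. By the theorem of turning tangents,
\begin{equation}\label{flux}
\int_{\Gamma_c}X\cdot\nu\,d\sigma=\int_{\Gamma_c}\partial_\tau\vartheta\,d\sigma=2\pi\quad\text{for all }c\in(L,1).
\end{equation}

We claim that
\begin{equation}\label{maxp}
p\le\max_{\Gamma_c}p\quad\text{in }\Omega_c.
\end{equation}
Suppose that this fails at $x_0\in\Omega_c$. On $\St_0$ the pressure has the constant value $p_0=-F(1)$. Choose $t_1,t_2$ with
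\[
\max_{\Gamma_c}p<t_1<t_2<p(x_0),\qquad p_0\notin[t_1,t_2],
\]
and a smooth nondecreasing function $\eta$ equal to $0$ on $(-\infty,t_1]$ and to $1$ on $[t_2,+\infty)$. Then $\eta(p)\equiv\eta(p_0)$ in a neighborhood of $\St_0$, and this neighborhood contains $\overline{\Omega_d}$ for some $d\in(c,1)$. Outside $\St$, the field $\eta(p)X$ is continuous and has the continuous divergence $\eta'(p)|v|^{-2}|\nabla p|^2$. So the divergence theorem applies to it, by mollification, and~\eqref{flux} yields
\[
0\le\int_{\Omega_c\setminus\Omega_d}\eta'(p)\frac{|\nabla p|^2}{|v|^2}\,dx=-2\pi\,\eta(p_0)\le0.
\]
Hence $\eta(p)$ is constant in $\overline{\Omega_c}$. But it equals $0$ on $\Gamma_c$ and $1$ at $x_0$. This contradiction proves~\eqref{maxp}.

Recall that $p=-F(u)-\frac12|\nabla u|^2$. In particular $p\le-F(c)$ on $\Gamma_c$, so~\eqref{maxp} gives~\eqref{P} for $L<c<u(x)$. The case $c=u(x)$ is trivial, and the case $c=L<u(x)$, if $L\in I$, follows from the continuity of $F$.
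\end{proof}

\section{The symmetric running minimum}\label{sec:min}

In this section and the next, $u\in\mathcal C^2(\RD)$ is any nonconstant solution of~\eqref{semilinear}, where $f=F'$, $F\in\mathcal C^1(I)$ and $I=u(\RD)$. We write
\[
H=\{x\in\RD:x_1>0\},\qquad\bar x=(-x_1,x_2),\qquad\bar u(x)=u(\bar x).
\]

\begin{definition}
The \emph{symmetric running minimum} of $u$ is the function $m:H\to I$ given by
\[
m(x)=\min_{[\bar x,x]}u=\min_{|t|\le1}u(tx_1,x_2).
\]
A point $z$ of the segment $[\bar x,x]$ with $u(z)=m(x)$ is called a \emph{minimum point for $x$}.
\end{definition}

\begin{lemma}\label{lem:m}
The function $m$ has the following properties.
\begin{enumerate}
\item It is nonincreasing in $x_1$, and $m\le\min\{u,\bar u\}$.
\item On each set $H\cap D(R)$ it is Lipschitz, and $m-C_R|x|^2$ is concave there for some constant $C_R$.
\item If $m$ is differentiable at $x$ and $z$ is a minimum point for $x$, then
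\[
\partial_1m(x)=-|\partial_1u(z)|,\qquad\partial_2m(x)=\partial_2u(z).
\]
If in addition $\partial_1m(x)\ne0$, then $z\in\{x,\bar x\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) is clear. The functions $u_t(x)=u(tx_1,x_2)$, $|t|\le1$, are uniformly bounded in $\mathcal C^2(\overline{D(R)})$, and $m$ is their infimum. This gives (2).

For (3), write $z=(tx_1,x_2)$. Since $m\le u_t$ with equality at $x$, we have $\nabla m(x)=(t\,\partial_1u(z),\partial_2u(z))$. Either $|t|=1$, or $z$ is an interior minimum point of $u$ on the segment and then $\partial_1u(z)=0$. We conclude by noting that $\partial_1m(x)\le0$.
\end{proof}

By (2), we may apply the theorems on second derivatives of convex functions in \cite[Sections 6.3 and 6.4]{EG92}, including Alexandrov's theorem. They give, in the sense of distributions in $H$,
\begin{equation}\label{alex}
\Delta m=g-\mu_0,
\end{equation}
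where $g\in L^1_{\rm loc}(H)$ and $\mu_0$ is a nonnegative singular Radon measure. Moreover, at a.e.\ $x\in H$ the function $m$ has a second order Taylor expansion, whose Hessian has trace $g(x)$.

For a locally Lipschitz function $w$ with values in $I$, define the vector field
\[
T[w]=\Big(\tfrac12(\partial_1w)^2-\tfrac12(\partial_2w)^2+F(w),\ \ \partial_1w\,\partial_2w\Big).
\]
This is a row of the stress-energy tensor, familiar from Hamiltonian identities~\cite{Gui08}. If $w$ is of class $\mathcal C^2$, then
\begin{equation}\label{divT}
\divv T[w]=\big(\Delta w+f(w)\big)\,\partial_1w.
\end{equation}
In particular $\divv T[u]=0$. For $m$, this conservation law becomes an inequality.

\begin{proposition}\label{prop:sign}
The distribution $\Lambda=\divv T[m]$ is a nonnegative Radon measure in $H$. Moreover, let $W\subseteq H$ be an open set in which $\Lambda=0$ and $\partial_1m\le-\kappa$ a.e., for some $\kappa>0$. Then $m\in\mathcal C^1(W)$.
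\end{proposition}

\begin{proof}
Let $x$ be a point where $m$ has a Taylor expansion as above and $\partial_1m(x)\ne0$. By Lemma~\ref{lem:m}, one of the functions $u$, $\bar u$ touches $m$ from above at $x$. Both solve~\eqref{semilinear}, so $g(x)+f(m(x))\le0$. Set
\[
h=(g+f(m))^+,\qquad\mu=(g+f(m))^-\,dx+\mu_0\ge0.
\]
By~\eqref{alex} and what we have just seen,
\begin{equation}\label{hmu}
\Delta m+f(m)=h-\mu,\qquad h\,\partial_1m=0\quad\text{a.e. in }H.
\end{equation}

Let a subscript $\e$ denote convolution with a standard nonnegative mollifier. We work on a fixed compact subset of $H$, with $\e$ small. There $m_\e$ takes values in a fixed compact subinterval of $I$, and $\partial_1m_\e\le0$. From~\eqref{divT} and~\eqref{hmu},
\begin{equation}\label{moll}
\divv T[m_\e]=\mu_\e\,|\partial_1m_\e|+\big(h_\e+f(m_\e)-(f(m))_\e\big)\,\partial_1m_\e.
\end{equation}
As $\e\to0$, we have $m_\e\to m$ uniformly, and $\nabla m_\e\to\nabla m$ boundedly and a.e. Hence $T[m_\e]\to T[m]$ in $L^1$. Also $h_\e\to h$ in $L^1$, and $f(m_\e)-(f(m))_\e\to0$ uniformly. So the last term in~\eqref{moll} converges in $L^1$ to $h\,\partial_1m=0$. Therefore
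\[
\Lambda=\lim_{\e\to0}\mu_\e|\partial_1m_\e|
\]
in the sense of distributions. Being a nonnegative distribution, $\Lambda$ is a Radon measure.

In $W$ the same formula gives $0=\Lambda\ge\kappa\mu$, so $\mu=0$. By~\eqref{hmu}, also $h=0$ a.e.\ in $W$. Thus $\Delta m=-f(m)$ is locally bounded in $W$, and $m\in\mathcal C^1(W)$ by elliptic regularity.
\end{proof}

The next estimate is the only place where~\eqref{P} is used.

\begin{proposition}\label{prop:mass}
If $u$ satisfies~\eqref{P}, then for every $R>0$,
\[
\Lambda\big(H\cap D(R)\big)\le\frac5R\,\mathcal E(2R).
\]
\end{proposition}

\begin{proof}
Let $Y=(Y_1,Y_2)=T[m]-T[u]$. This field is essentially bounded on bounded subsets of $H$, and $\divv Y=\Lambda$.

By Lemma~\ref{lem:m}(3), for a.e.\ $x\in H$ we have $Y_1(x)=T_1[u](z)-T_1[u](x)$, where $z$ is a minimum point for $x$. Since $|z-x|\le2x_1$ and $T_1[u]$ is continuous,
\begin{equation}\label{trace}
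\|Y_1\|_{L^\infty(D(2R)\cap\{0<x_1<2\e\})}\to0\quad\text{as }\e\to0.
\end{equation}

Next, set $e(x)=|\nabla u(x)|^2+|\nabla u(\bar x)|^2$. By Lemma~\ref{lem:m}(3) again, at a.e.\ point either $\partial_1m=0$ or $|\nabla m|^2\le e$. In both cases $(\partial_1m)^2\le e$ and $|\partial_1m\,\partial_2m|\le e/2$. Moreover, \eqref{P} with $c=m(x)$ gives $F(m)-F(u)\le\frac12|\nabla u|^2$. Consequently, a.e.\ in $H$,
\begin{equation}\label{Ybound}
Y_1\le\tfrac12(\partial_1m)^2+(\partial_2u)^2\le\tfrac32\,e,\qquad|Y_2|\le e.
\end{equation}

Take a radially nonincreasing function $\chi\in\mathcal C_c^\infty(D(2R))$ with $\chi=1$ in $D(R)$ and $|\nabla\chi|\le2/R$. Take also a smooth nondecreasing function $\theta$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,+\infty)$. Testing $\divv Y=\Lambda$ with $\chi\,\theta(x_1/\e)$, we obtain
\[
\int_H\chi\,\theta(x_1/\e)\,d\Lambda=-\int_H\theta(x_1/\e)\,Y\cdot\nabla\chi\,dx-\frac1\e\int_H\chi\,\theta'(x_1/\e)\,Y_1\,dx.
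\]
By~\eqref{trace}, the last term tends to $0$ as $\e\to0$. Since $\partial_1\chi\le0$ in $H$, the upper bound on $Y_1$ in~\eqref{Ybound} is enough to give
\[
-Y\cdot\nabla\chi=Y_1|\partial_1\chi|-Y_2\,\partial_2\chi\le\frac5R\,e.
\]
Letting $\e\to0$ and using $\int_{H\cap D(2R)}e\,dx=\mathcal E(2R)$, we get the result.
\end{proof}

\section{Radial symmetry for semilinear equations}\label{sec:radial}

We keep the setting of Section~\ref{sec:min}. In particular, $f$ is merely continuous on the range of $u$.

\begin{theorem}\label{thm:rad}
Assume that $u$ satisfies~\eqref{G} and~\eqref{P}. Let $J$ be an open interval of regular values of $u$ such that $\Omega_c=\{u>c\}$ is nonempty, bounded and connected for every $c\in J$. Then the sets $\Omega_c$, $c\in J$, are concentric disks.
\end{theorem}

We first prove that $u$ is locally symmetric in the sense of~\cite{Bro00}. Call a segment $[a,b]$ an \emph{admissible chord} if
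\[
u(a)=u(b)<u\ \text{ on the open segment }(a,b),
\]
and
\[
\nabla u(a)\cdot(b-a)>0>\nabla u(b)\cdot(b-a).
\]

\begin{lemma}\label{lem:refl}
Assume~\eqref{G} and~\eqref{P}. If $[a,b]$ is an admissible chord and $\xi=(b-a)/|b-a|$, then
\begin{equation}\label{refl}
\nabla u(b)=\nabla u(a)-2\big(\nabla u(a)\cdot\xi\big)\,\xi.
\end{equation}
\end{lemma}

\begin{proof}
The hypotheses are invariant under rigid motions; for~\eqref{G} this follows from $D_q(R)\subseteq D(R+|q|)$. We may thus assume that $b\in H$ and $a=\bar b$. By Proposition~\ref{prop:mass} and~\eqref{G}, $\Lambda=0$ in $H$.

The only minimum points for $b$ are $a$ and $b$. By compactness, if $x$ is close to $b$ then every minimum point for $x$ is close to $a$ or to $b$, and $\partial_1u\ne0$ at both of these points. So Lemma~\ref{lem:m}(3) gives $\partial_1m\le-\kappa<0$ a.e.\ near $b$. By Proposition~\ref{prop:sign}, $m$ is differentiable at $b$. Both $u$ and $\bar u$ touch $m$ from above at $b$, hence $\nabla u(b)=\nabla m(b)=\nabla\bar u(b)$. This is~\eqref{refl}.
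\end{proof}

The passage from~\eqref{refl} to circles is in the spirit of \cite[Theorem 6.1]{Bro00}. We give a direct argument.

\begin{proof}[Proof of Theorem~\ref{thm:rad}]
For $c\in J$, the set $\partial\Omega_c=\{u=c\}$ is a compact one-dimensional $\mathcal C^2$ manifold.

\medskip
\noindent{\bf Step 1. Each $\Omega_c$ is a disk, and $|\nabla u|$ is constant on $\partial\Omega_c$.}
\medskip

Let $D$ be an open disk of largest radius contained in $\Omega_c$, and let $K=\partial D\cap\partial\Omega_c$. The compact set $K$ has at least two points, since otherwise $D$ could be slightly translated and then enlarged. At each point of $K$, the vector $\nabla u$ is a positive multiple of the inner normal to $D$. So any two distinct points of $K$ span an admissible chord.

We show that $K$ is open in $\partial D$. Let $b\in K$, choose $a\in K\setminus\{b\}$, and put the origin at $a$. Set
\[
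n=\nabla u(0),\qquad\psi(x)=\frac{n\cdot x}{|x|^2}.
\]
The center of $D$ is a positive multiple of $n$, so $\partial D\setminus\{0\}$ is a level set of $\psi$.

As $x\to b$, the functions $t\mapsto u(tx)$ converge to $t\mapsto u(tb)$ in $\mathcal C^1([0,1])$. Hence $[0,x]$ is admissible for all $x$ in a small open arc $\gamma\subset\partial\Omega_c$ containing $b$. By Lemma~\ref{lem:refl},
\[
\nabla\psi(x)=\frac1{|x|^2}\Big(n-2\,\frac{n\cdot x}{|x|^2}\,x\Big)=\frac{\nabla u(x)}{|x|^2}\quad\text{for }x\in\gamma.
\]
This vector is normal to $\gamma$, so $\psi$ is constant on $\gamma$. Therefore $\gamma$ is an open arc of $\partial D$, and it is a neighborhood of $b$ in $\partial D$ contained in $K$.

It follows that $K=\partial D$. Since $\Omega_c$ is connected, $\Omega_c=D$. Finally, \eqref{refl} shows that $|\nabla u|$ has the same value $V(c)>0$ at all points of $\partial D$.

\medskip
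\noindent{\bf Step 2. The disks are concentric.}
\medskip

The function $V$ is continuous in $J$, as one sees along segments transversal to the level sets. Take $c<d$ in $J$ and $x\in\partial\Omega_c$, and set
\[
A=\{c\le u\le d\},\qquad\ell=\int_c^d\frac{ds}{V(s)}.
\]
The integral curve of $\nabla u/|\nabla u|^2$ starting at $x$ stays in the compact set $A$ until it reaches $\partial\Omega_d$, and its length up to that point is $\ell$. Hence $\operatorname{dist}(x,\Omega_d)\le\ell$.

Conversely, the shortest segment from $x$ to $\overline{\Omega_d}$ lies in $A$, because $\overline{\Omega_c}$ is convex. The function $y\mapsto\int_c^{u(y)}ds/V(s)$ has gradient of norm $1$ in $A$, and it takes the values $0$ and $\ell$ at the ends of that segment. So $\operatorname{dist}(x,\Omega_d)\ge\ell$.

All points of the circle $\partial\Omega_c$ are therefore at the same distance from the center of $\Omega_d$, and the two disks are concentric.
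\end{proof}

\section{Proof of Theorem~\ref{thm}}\label{sec:main}

Suppose that $v\not\equiv0$. By~\ref{A1}, the set $\St$ has exactly one bounded component, and we normalize $u$ as in~\ref{A2}. Statements i), ii) and iii) allow us to apply Theorem~\ref{thm:rad} with $J=(L,1)$. The sets $\{u>c\}$, $L<c<1$, are thus disks with a common center $q$. Since $L\le u\le1$, the function $u$ is radially symmetric and nonincreasing about $q$. By i), $\RD\setminus\St=\{L<u<1\}$ is an annulus of the stated form.

Assume now that $v\in L^2(\RD)$, and write $r=|x-q|$ and $|v(x)|=W(r)$. By~\eqref{Eu}, the pressure is radial and $p'(r)=W(r)^2/r$. This function is integrable at infinity, so we can choose
\[
p(r)=-\int_r^{+\infty}\frac{W(s)^2}{s}\,ds\le0,
\]
which tends to $0$ as $r\to+\infty$. By Tonelli's theorem,
\[
-\int_\RD p\,dx=\pi\int_0^{+\infty}W(s)^2s\,ds=\frac12\int_\RD|v|^2\,dx.
\]
Hence $p$ and $B=p+\frac12|v|^2$ are integrable, and $\int_\RD B\,dx=0$. \qed

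\medskip

We finish with the examples announced in the introduction.

\begin{remark}\label{rem:saddle}
Linear energy growth does not suffice, even if $\St$ is a single point. Consider the saddle solution of the elliptic sine-Gordon equation (see~\cite{LW22}), written as
\[
u=\arctan e^{w},\qquad w=\log\cosh x_2-\log\cosh x_1.
\]
A direct computation gives
\[
\nabla u=\frac{(-\tanh x_1,\ \tanh x_2)}{2\cosh w},\qquad\Delta u=-\frac{\tanh w}{\cosh w}=\frac12\sin4u.
\]
So $v=(\nabla u)^\perp$ solves~\eqref{Eu}, it is not circular, and $\St=\{0\}$. Since $w$ differs from $|x_2|-|x_1|$ by at most $\log2$, we have $|v(x)|\le Ce^{-||x_1|-|x_2||}$. Therefore $\mathcal E(R)\le CR$.

In this example $v$ does not tend to zero at infinity. We do not know whether Theorem~\ref{thm} remains true if~\eqref{G} is replaced by the condition $v\to0$, with no rate.
\end{remark}

\begin{remark}\label{rem:two}
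Let $\phi(x)=\exp(-1/(1-|x|^2))$ in $D(1)$ and $\phi=0$ elsewhere, and set
\[
u(x)=\phi(x_1-2,x_2)+\phi(x_1+2,x_2).
\]
This defines a smooth, compactly supported, noncircular solution of~\eqref{Eu}. Its stagnation set consists of the two points $(\pm2,0)$ and one unbounded component.
\end{remark}

\begin{remark}\label{rem:decay}
Let $W$ be smooth and positive in $(0,+\infty)$, with $W(r)=r$ near $0$, $W(n)=n$ for all integers $n\ge1$, and $\int_0^{+\infty}W^2r\,dr<+\infty$. Such a function is obtained by making the peaks at the integers narrow enough. Then $v=W(|x|)\,x^\perp/|x|$ is a finite energy solution with $\St=\{0\}$, and both $v$ and $B$ are unbounded. Moreover $\int_{D(n)}\omega\,dx=2\pi n^2$, so $\omega$ is not integrable and does not tend to zero. Thus the conclusions of \cite[Theorem 1.2]{DER} that are absent from Theorem~\ref{thm} are false without~\eqref{H}.
\end{remark}

\end{document}
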